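\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\title{Universal dynamical stability of hyperk\"ahler four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\providecommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divop}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\sys}{\mathfrak{s}}
\newtheoremstyle{break}{12pt}{12pt}{\itshape}{}{\bfseries}{}{\newline}%
  {\thmname{#1}\thmnumber{ #2}\thmnote{ \normalfont{(#3)}}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{break}
\newtheorem{lemma}{Lemma}[section]
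\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
We prove that there is a universal $\eps>0$ such that the Ricci flow starting at any metric that is $(1+\eps)$-bi-Lipschitz to a hyperk\"ahler metric on a closed four-manifold exists for all times and converges smoothly to a hyperk\"ahler metric. No bound on the curvature, volume or diameter of either metric is assumed. In particular, the basin of attraction of the Ricci-flat metrics on K3 has a definite $C^0$-radius over the entire moduli space, including its orbifold and collapsing ends.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold. The stationary solutions of Hamilton's Ricci flow,
\begin{equation}\label{eq.RF}
\dt g(t)=-2\Rc_{g(t)},
\end{equation}
are the Ricci-flat metrics, and one would like to know which initial metrics flow to them. The local theory is well understood. Following work of Guenther-Isenberg-Knopf \cite{GIK}, Sesum \cite{Ses} and Haslhofer \cite{Has}, it was shown by Haslhofer-M\"uller \cite{HM} that a Ricci-flat metric $\hat g$ is dynamically stable precisely if it is a local maximizer of Perelman's $\lambda$-functional. This covers all metrics with a parallel spinor, cf.\ \cite{DWW,Has}. For the ALE case see \cite{DK,KP,SW}.

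In these theorems the neighborhood of $\hat g$ depends on $\hat g$, for instance through its curvature and the spectrum of its Lichnerowicz Laplacian. They give no control as $\hat g$ degenerates, and on the K3 surface $\hat g$ can degenerate in many ways: it can converge to an orbifold, or collapse to a space of dimension one, two or three with unbounded curvature \cite{GW,Fos,HSVZ,SZ}. The global picture is known for K\"ahler initial metrics, by Cao's theorem \cite{Cao}. For general perturbations, a $C^0$-neighborhood of universal size is known when $\hat g$ is flat, by the work of Schn\"urer-Schulze-Simon \cite{SSS} and Koch-Lamm \cite{KL}. Here we obtain such a neighborhood for all known closed Ricci-flat four-manifolds at once.

\begin{thm}[Universal dynamical stability]\label{thm.stability}
There is a universal $\eps>0$ with the following property. Let $(M^4,\hat g)$ be a closed hyperk\"ahler manifold, or a finite quotient of one, and let $g_0$ be a smooth metric with
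\begin{equation}
(1+\eps)^{-1}\hat g\leq g_0\leq(1+\eps)\hat g .
\end{equation}
Then the Ricci flow starting at $g_0$ exists for all times and converges exponentially in $C^\infty$ to a smooth Ricci-flat metric on $M$.
\end{thm}

The convergence holds without pulling back by diffeomorphisms. The reference metric $\hat g$ can in fact be dispensed with. A \emph{frame} on an oriented Riemannian four-manifold is a triple $\Sigma=(\Sigma_1,\Sigma_2,\Sigma_3)$ of self-dual two-forms with $\langle\Sigma_i,\Sigma_j\rangle=2\delta_{ij}$. A metric is hyperk\"ahler if and only if it has a frame consisting of closed forms. We call a metric \emph{$\eps$-almost hyperk\"ahler} if there are a frame $\Sigma$ and closed two-forms $\omega_1,\omega_2,\omega_3$, all smooth, such that
\begin{equation}\label{eq.almost}
\sup_M\abs{\Sigma_i-\omega_i}\leq\eps,\qquad i=1,2,3 .
\end{equation}
This condition is scale invariant and involves no derivative of the metric.

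\begin{thm}[Convergence for almost hyperk\"ahler metrics]\label{thm.convergence}
There are universal constants $\eps_0>0$ and $C<\infty$ such that the following holds. If $(M^4,g_0)$ is closed and $\eps$-almost hyperk\"ahler with $0<\eps\leq\eps_0$, then the Ricci flow starting at $g_0$ exists for all times and converges exponentially in $C^\infty$ to a hyperk\"ahler metric $g_\infty$. Moreover, $\abs{\Vol(g_\infty)/\Vol(g_0)-1}\leq C\eps^2$, and $g_\infty$ has a parallel frame $\Sigma^\infty$ such that the harmonic representatives of $[\Sigma^\infty_i]-[\omega_i]$ have $L^2$-norm at most $C\eps\Vol(g_\infty)^{1/2}$.
\end{thm}

\begin{rem}
A hypersymplectic triple in the sense of Donaldson \cite{Don} whose matrix $(\omega_i\wedge\omega_j)$ is pointwise close to a multiple of the identity determines an almost hyperk\"ahler metric. That hypersymplectic four-manifolds carry some hyperk\"ahler metric was conjectured by Donaldson, and a proof appeared recently in \cite{OA1}. The point of Theorem \ref{thm.convergence} is that the Ricci flow finds one, without passing through singularities and without degenerating at infinite time.
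\end{rem}

We do not claim that $g(t)$ stays $C^0$-close to $g_0$, and we obtain no universal pointwise bound for the Ricci tensor. What can be controlled is the self-dual half of the geometry. This is the content of our main estimate.

\begin{thm}[Self-dual curvature estimate]\label{thm.estimate}
In the situation of Theorem \ref{thm.convergence}, as long as the Ricci flow exists there are frames $\Sigma(t)$ for $g(t)$ and closed forms $\omega_i(t)\in[\omega_i]$ such that
\begin{equation}\label{eq.main}
\abs{\D\Sigma}\leq\frac{C\eps}{\sqrt t},\qquad \abs{W^+}+\abs{R}\leq\frac{C\eps}{t},\qquad
\int_{B_t(x,\sqrt t)}\abs{\Sigma-\omega}^2\leq C\eps^2\abs{B_t(x,\sqrt t)}
\end{equation}
for all $x\in M$ and $t>0$.
\end{thm}

In outline, the proof goes as follows. It is well known that the Levi-Civita connection evolves by Yang-Mills flow. We evolve $\Sigma$ by a harmonic flow of structures, cf.\ \cite{LS}, so that its connection form $a$ solves a heat equation in which the curvature does not appear. The difference $\beta=\Sigma-\omega$ solves the Hodge heat equation up to a term quadratic in $a$, and $\abs{d\beta}$ controls $\abs a$. Because of $W^-$ there is no maximum principle for $\beta$, but there is an energy inequality that does not see $W^-$. As in Koch-Lamm \cite{KL}, we combine a pointwise bound with a square function bound. Two things are new. First, we need to control $\beta$ only on average, since the mean value inequality for $a$ allows us to absorb the nonlinear term. Second, we localize with weights that are built backwards in time along the flow itself. The geometric input consists of Bamler's heat kernel bounds \cite{Bam}, which are insensitive to collapsing.

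Theorem \ref{thm.estimate} leaves open that a Kronheimer space bubbles off, in finite or infinite time. As in Fine \cite{Fin} and Fine-Yao \cite{FY}, we use the holomorphic spheres in such a bubble to exclude it. In our case this is done by a differential inequality for the least area of a cycle of self-intersection $-2$. At finite times one could instead appeal to the recent extension theorem \cite{OA2}, but we do not use it. Our arguments are specific to dimension four, and they say nothing about whether unstable closed Ricci-flat manifolds exist.

\section{The self-dual curvature estimate}

Throughout, $C$ and $c$ denote positive universal constants. We write $\Delta$ for the rough Laplacian, $\Box=\dt-\Delta$, and $\Delta_H=dd^*+d^*d$. Integrals are taken over $M$ with respect to the current metric unless stated otherwise.

We view $\Rm$ as an operator on two-forms, equal to the identity on the unit sphere. Let $\Rm^+$ be its restriction to $\Lambda^+$, and let $A=W^++R/12$ be the self-dual part of $\Rm^+$. With $(\Rc\cdot\sigma)(X,Y)=\sigma(\Rc X,Y)+\sigma(X,\Rc Y)$, the Weitzenb\"ock formula reads
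\begin{equation}\label{eq.weitz}
\Delta_H\sigma=-\Delta\sigma+\Rc\cdot\sigma-2\Rm(\sigma).
\end{equation}
The action of the trace-free part $\Rc_0$ is symmetric and interchanges $\Lambda^+$ and $\Lambda^-$, and
\begin{equation}\label{eq.Rc0}
\Rc_0\cdot\sigma=2\Rm(\sigma)^-\qquad\text{for }\sigma\in\Lambda^+ .
\end{equation}
In particular $A$, $R$ and $\Rc$ are images of $\Rm^+$ under parallel linear maps.

Given a frame, write $\D\Sigma_i=\sum_ja_{ij}\otimes\Sigma_j$, where $a=(a_{ij})$ is a skew matrix of one-forms. The curvature $da-a\wedge a$ of $\Lambda^+$ has the entries $\pm\Rm(\Sigma_i)$. Hence, setting $(a_1,a_2,a_3)=\pm(a_{23},a_{31},a_{12})$ with the appropriate sign, we have
\begin{equation}\label{eq.curv}
\Rm(\Sigma_i)=da_i+a*a .
\end{equation}
Here $*$ denotes contractions using $g$ and $\Sigma$.

\begin{lemma}[Estimates for a frame]\label{lem.frame}
For every frame, every tensor field $S$ and every self-dual form $\sigma$,
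\begin{align}
\abs a&\leq C\abs{d\Sigma},\label{eq.torsion}\\
\Big|\int\langle\Rm^+,S\rangle\Big|&\leq C\int\big(\abs a\abs{\D S}+\abs a^2\abs S\big),\label{eq.div}\\
\int\abs{\D\sigma}^2&\leq C\int\big(\abs{d\sigma}^2+\abs a^2\abs\sigma^2\big).\label{eq.sd}
\end{align}
The estimate \eqref{eq.div} also holds with $A$, $\Rc$ or $R$ in place of $\Rm^+$.
\end{lemma}

\begin{proof}
Let $J_i$ be the almost complex structure given by $\Sigma_i$. The Hodge dual of $d\Sigma_1$ is $\pm(J_3a_2-J_2a_3)=\pm J_1(J_2a_2+J_3a_3)$, and cyclically. Three vectors are determined by their pairwise sums, which gives \eqref{eq.torsion}. By \eqref{eq.curv}, $\Rm^+=\frac12\sum_ida_i\otimes\Sigma_i+a*a$, so \eqref{eq.div} follows by integration by parts. Finally, pair \eqref{eq.weitz} with $\sigma$, use $\abs{d^*\sigma}=\abs{d\sigma}$, and apply \eqref{eq.div} to the curvature terms. This bounds $\int\abs{\D\sigma}^2$ by $C\int(\abs{d\sigma}^2+\abs a\abs\sigma\abs{\D\sigma}+\abs a^2\abs\sigma^2)$, and \eqref{eq.sd} follows.
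\end{proof}

Now let $g(t)$ be the Ricci flow starting at $g_0$, and let $\Sigma(0)$ and $\omega(0)$ be as in \eqref{eq.almost}. Let $D_t$ be Uhlenbeck's metric time derivative, so that $D_t\sigma=\dt\sigma+\Rc\cdot\sigma$ on two-forms. We evolve the frame by
\begin{equation}\label{eq.frameflow}
D_t\Sigma_i=\sum_j(\divop a_{ij})\Sigma_j=\Delta\Sigma_i+a*a .
\end{equation}
Relative to a $D_t$-parallel frame, this is the harmonic map heat flow into $SO(3)$ up to lower order terms. Its solution therefore exists as long as $g(t)$ is smooth and $\abs a$ stays bounded.

By the contracted Bianchi identity, the commutator $[D_t,\D_k]$ equals the divergence $\D^pF_{pk}$ of the curvature $F$ of $\D$. In the frame $\Sigma$ the connection $(\D,D_t)$ has the form $a-(d^*a)\,dt$, so this identity becomes
\begin{equation}
\dt a=-\Delta_Ha+a*\D a+a*a*a .
\end{equation}
The Ricci term in Bochner's formula for one-forms cancels the one coming from \eqref{eq.RF}. Thus
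\begin{equation}\label{eq.a}
\Box\abs a^2\leq-\abs{\D a}^2+C\abs a^4 .
\end{equation}
Next, by \eqref{eq.weitz}, \eqref{eq.curv} and \eqref{eq.frameflow}, we have $\dt\Sigma_i=-\Delta_H\Sigma_i-2da_i+a*a$. We define $\omega_i(t)$ by the linear equation $\dt\omega_i=-\Delta_H\omega_i-2da_i$. Then $d\omega_i$ solves the Hodge heat equation with zero initial value. So $\omega_i$ stays closed, $\dt\omega_i$ is exact, and $[\omega_i]$ is constant. The triple $\beta=\Sigma-\omega$ satisfies
\begin{equation}\label{eq.beta}
\dt\beta=-\Delta_H\beta+a*a,\qquad\abs a\leq C\abs{d\beta}.
\end{equation}

\begin{lemma}[Energy inequality]\label{lem.energy}
Let $\chi=e^\varphi$ be a Lipschitz weight, let $m(t)=\sup_M(\abs{\D\varphi}^2+\abs{\dt\varphi})$, and set
\[
X(t)=\int\abs\beta^2\chi,\qquad Y(t)=\int\abs a^2\chi,\qquad V(t)=\int\chi .
\]
Then, for almost every $t$,
\begin{equation}\label{eq.energy}
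X'+cY\leq C\int\abs a^2\abs\beta^2\chi+CmX,\qquad\abs{V'}\leq CY+CmV .
\end{equation}
\end{lemma}

\begin{proof}
The second inequality follows from $V'=\int(\dt\varphi-R)\chi$ and \eqref{eq.div}. For the first, put $H^2=\abs{d\beta}^2+\abs{d^*\beta}^2$. The scalar curvature terms coming from the norm and from the volume form cancel, so \eqref{eq.beta} gives
\begin{equation}\label{eq.X}
X'\leq-\int H^2\chi+C\int\abs a^2\abs\beta\chi+4\int\langle\Rc_0\cdot\beta^+,\beta^-\rangle\chi+CmX .
\end{equation}
Write $\beta_i^+=\sum_jf_{ij}\Sigma_j$. By \eqref{eq.Rc0} and \eqref{eq.curv},
\[
\langle\Rc_0\cdot\beta^+,\beta^-\rangle=2\sum_{i,j}f_{ij}\langle da_j,\beta_i^-\rangle+O(\abs a^2\abs\beta^2).
\]
We integrate by parts. The only derivative of $\beta^-$ that appears is $d^*\beta^-$. Since $\abs{d^*\beta^\pm}=\abs{d\beta^\pm}\leq H$ and $\abs{df}\leq C(\abs{\D\beta^+}+\abs a\abs\beta)$, the third term in \eqref{eq.X} is at most
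\[
C\int\abs a\abs\beta\big(H+\abs{\D\beta^+}+\abs a\abs\beta+\abs{\D\varphi}\abs\beta\big)\chi .
\]
Applying \eqref{eq.sd} to $\chi^{1/2}\beta_i^+$ yields $\int\abs{\D\beta^+}^2\chi\leq C\int(H^2+\abs a^2\abs\beta^2)\chi+CmX$. The claim now follows from Young's inequality and $\abs a\leq CH$.
\end{proof}

Let $K(x,t;y,s)$ be the heat kernel of $\Box$, and consider the probability measures $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_{g(s)}$. Recall that $\frac{d}{ds}\int u\,d\nu_{x,t;s}=\int\Box u\,d\nu_{x,t;s}$. If $\Box u=0$, then $\Box\abs{\D u}^2=-2\abs{\D^2u}^2$ and $\Box\abs{\D u}\leq0$. In particular, the heat equation preserves bounds for $\abs{\D u}$, and for positive solutions it preserves bounds for $\abs{\D\log u}$.

\begin{lemma}[Mean value estimates]\label{lem.mean}
Suppose $\abs a\leq\alpha$ on $M\times[t-r^2,t]$, where $\alpha r\leq c$. Then, for all $x\in M$ and $s\in[t-r^2,t)$,
\begin{equation}\label{eq.mean}
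\abs a^2(x,t)\leq2\int\abs a^2\,d\nu_{x,t;s},\qquad\abs A(x,t)\leq C\alpha/r .
\end{equation}
If $\Box u=0$ and $\abs{\D u}\leq L$ on $M\times[t-r^2,t]$, then $\abs{\dt u}(x,t)\leq CL/r$.
\end{lemma}

\begin{proof}
Write $\nu_s=\nu_{x,t;s}$. Integrating \eqref{eq.a} against $\nu_s$ gives the first inequality. Together with \eqref{eq.curv} it also gives
\begin{equation}\label{eq.carleson}
\int_{t-r^2}^t\int\abs{\Rm^+}^2\,d\nu_s\,ds\leq C\alpha^2 .
\end{equation}
Hence $\int\abs A\,d\nu_s\leq C\alpha/r$ for some $s$. The reaction term in Hamilton's equation for $A$ is quadratic in $\Rm^+$ \cite{Ham86}, so $\Box\abs A\leq C\abs{\Rm^+}^2$ weakly. Integrating from $s$ to $t$ gives the bound for $A$.

The last claim is in the spirit of Bamler-Zhang \cite{BZ}. We have $\int_{t-r^2}^t\int\abs{\D^2u}^2d\nu_s\,ds\leq L^2$, so $\int\abs{\Delta u}\,d\nu_s\leq CL/r$ for some $s$. Since $\Box\Delta u=2\langle\Rc,\D^2u\rangle$, Cauchy-Schwarz and \eqref{eq.carleson} give $\abs{\Delta u}(x,t)\leq CL/r+CL\alpha$.
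\end{proof}

For the rest of this section we work on a time interval $[0,T]$ on which
\begin{equation}\label{eq.H1}
\abs a\leq\delta/\sqrt t ,
\end{equation}
where $\delta>0$ is a small universal constant to be fixed below. Lemma \ref{lem.mean} then applies with $r^2=t/2$, and in particular $\abs R\leq C\delta/t$.

We use the following results of Bamler \cite[Sections 3 and 5--8]{Bam} about the pointed Nash entropy $\NN_{x,t}(\tau)$. They hold with universal constants for every Ricci flow on a closed four-manifold that starts at time zero, since such a flow satisfies $R\geq-2/t$. Let $0<r^2\leq t/2$ and $s=t-r^2$.

\medskip
(B1) The function $\tau\mapsto\NN_{x,t}(\tau)$ is nonincreasing. For fixed $s$, the function $\NN_s^*(x,t)=\NN_{x,t}(t-s)$ satisfies $\abs{\D\NN^*_s}\leq C/r$ and $\Box\NN_s^*\geq-2/r^2$.

\medskip
(B2) We have $\abs{B_t(x,2r)}\leq Cr^4\exp\NN_{x,t}(r^2)$. If $R\leq r^{-2}$ on $M\times[s,t]$, then also $\abs{B_t(x,r)}\geq cr^4\exp\NN_{x,t}(r^2)$.

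\medskip
(B3) There is a point $z$, called a center of $\nu_{x,t;s}$, with $\int d_s(z,\cdot)^2d\nu_{x,t;s}\leq Cr^2$ and
\[
K(x,t;y,s)\leq Cr^{-4}\exp\big(-\NN_{x,t}(r^2)-d_s(z,y)^2/9r^2\big).
\]

(B4) For all $0<s'<t$, the kernel $K=K(x,t;\cdot,s')$ satisfies $\int(\abs{\D K}^2/K+RK)\leq2/(t-s')$.

\medskip
By (B2) and the scalar curvature bound, $g(t)$ is volume doubling up to the scale $\sqrt{t/2}$. By the usual chaining argument, volumes then grow at most exponentially. Thus there is a universal $b\geq 1$ such that, for all $r\leq\sqrt t$,
\begin{equation}\label{eq.doubling}
\abs{B_t(y,r)}\leq Ce^{Cd_t(x,y)/r}\abs{B_t(x,r/2)},\qquad\int e^{-b\,d_t(x,\cdot)/r}\leq C\abs{B_t(x,r)} .
\end{equation}
Moreover, if $3t/4\leq s<t$, $r=\sqrt{t-s}$, and $z$ is a center of $\nu_{x,t;s}$, then
\begin{equation}\label{eq.gauss}
K(x,t;y,s)\leq\frac{C\exp(-d_s(z,y)^2/9r^2)}{\max\{\abs{B_t(x,r)},\abs{B_s(z,r)}\}} .
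\end{equation}
Indeed, applying (B1) to $\NN^*_{s-r^2}$ on $[s,t]$, we get
\[
\NN_{x,t}(r^2)\geq\NN_{x,t}(2r^2)\geq\int\NN^*_{s-r^2}\,d\nu_{x,t;s}-C\geq\NN_{z,s}(r^2)-C ,
\]
so \eqref{eq.gauss} follows from (B2) and (B3).

To localize Lemma \ref{lem.energy} we need weights with a prescribed value at the final time. Since we have no pointwise bound for $\Rc$, a Lipschitz function at time $t$ may have a huge gradient at earlier times. The next lemma gets around this.

\begin{lemma}[Backward extension of Lipschitz functions]\label{lem.backward}
There is a universal $C_0\geq2$ such that the following holds for every $\theta\in(0,1/2]$, provided $\delta\leq\delta(\theta)$. Let $t\in(0,T]$, and let $\psi$ be a smooth function with $\abs{\D\psi}_{g(t)}\leq L$. Then there is a solution of $\Box u=0$ on $M\times[\theta t,T]$ with
\[
\abs{\D u}\leq C_0L,\qquad\abs{\partial_su}(\cdot,s)\leq C_0L/\sqrt s,\qquad\abs{u(\cdot,t)-\psi}\leq C_0L\sqrt t .
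\]
\end{lemma}

\begin{proof}
Put $s_0=\theta t/4$, and let $v$ solve the backward heat equation $(\partial_s+\Delta)v=0$ on $[s_0,t]$ with $v(\cdot,t)=\psi$. For $s\in[s_0,t)$ put $s^+=\min\{t,4s/3\}$. We claim that
\begin{equation}\label{eq.claim}
\int\abs{\D v}^2d\nu_{x,t';s}\leq CL^2\qquad\text{for all }x\in M,\ t'\in[s^+,t],
\end{equation}
with $C$ independent of $\theta$.

By the semigroup property it suffices to treat $t'=s^+$. Let $r=\sqrt{s^+-s}$, and let $z$ be a center of $\nu_{x,s^+;s}$. Solve $\Box w=0$ on $[s,t]$ with $w(\cdot,s)=e^{-b\,d_s(z,\cdot)/r}$, so that $\abs{\D\log w}\leq b/r$. By Bochner's formula, \eqref{eq.div} and Young's inequality, at times $\tau\in(s,t)$ we have
\begin{align*}
\frac{d}{d\tau}\int\abs{\D v}^2w&=\int\big(2\abs{\D^2v}^2+4\Rc(\D v,\D v)-R\abs{\D v}^2\big)w\\
&\geq-C\delta\Big(\frac1{r\sqrt\tau}+\frac1\tau\Big)\int\abs{\D v}^2w .
\end{align*}
Either $r^2=t-s\leq s/3$ or $r^2=s/3$. In both cases the last bracket has integral at most $C/\theta$ over $[s,t]$. Also $\frac d{d\tau}\int w=-\int Rw$. Hence, for $\delta\leq\delta(\theta)$,
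\[
\int\abs{\D v}^2w\,\Big|_s\leq2L^2\int w\,\Big|_t\leq4L^2\int w\,\Big|_s\leq CL^2\abs{B_s(z,r)} .
\]
By \eqref{eq.gauss} we have $K(x,s^+;\cdot,s)\leq Cw(\cdot,s)/\abs{B_s(z,r)}$, and \eqref{eq.claim} follows.

Now let $u$ solve $\Box u=0$ on $[s_0,T]$ with $u(\cdot,s_0)=v(\cdot,s_0)$. Since $\Box\abs{\D u}^2\leq0$, \eqref{eq.claim} gives $\abs{\D u}\leq CL$ from the time $s_0^+=\theta t/3$ on. The bound for $\partial_su$ then follows from Lemma \ref{lem.mean}. Finally, $\int v\,d\nu_{x,t;s}$ equals $u(x,t)$ for $s=s_0$ and tends to $\psi(x)$ as $s\to t$. By \eqref{eq.claim} and (B4),
\[
\Big|\frac d{ds}\int v\,d\nu_{x,t;s}\Big|=2\Big|\int\langle\D v,\D K\rangle\Big|\leq CL\Big(\frac1{t-s}+\frac1s\Big)^{1/2}.
\]
Integration in $s$ gives the last estimate.
\end{proof}

We now fix $\theta=C_0^{-4}$ and require $\delta\leq\delta(\theta)$.

\begin{lemma}[Weights]\label{lem.weights}
For every $x\in M$ and $t\in(0,T]$ there is a continuous function $\varphi$ on $M\times[0,t]$, locally Lipschitz for positive times, such that
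\begin{equation}\label{eq.weight}
\abs{\D\varphi}(\cdot,s)\leq Ct^{-1/4}s^{-1/4},\qquad\abs{\partial_s\varphi}(\cdot,s)\leq Ct^{-1/4}s^{-3/4}.
\end{equation}
Moreover, $\Box\varphi=0$ on $[t/2,t]$, and $\abs{\varphi(\cdot,t)+b\,d_t(x,\cdot)/\sqrt t}\leq C$.
\end{lemma}

\begin{proof}
Put $t_j=\theta^jt$ and $L_j=2bC_0^{j+1}/\sqrt t=2bC_0(t\,t_j)^{-1/4}$. Let $u_0$ be given by Lemma \ref{lem.backward}, applied at time $t$ to a smooth approximation of $-b\,d_t(x,\cdot)/\sqrt t$. Inductively, let $u_j$ be given by the same lemma, applied at time $t_j$ to $u_{j-1}(\cdot,t_j)$. Then $\abs{\D u_j}\leq L_j$ and $\abs{\partial_su_j}\leq L_j/\sqrt s$ on $[t_{j+1},t]$, and $\abs{u_j-u_{j-1}}\leq CL_j\sqrt{t_j}$ on $[t_j,2t_j]$.

Set $\varphi=u_0$ on $[2t_1,t]$. For $j\geq1$, set $\varphi=u_j$ on $[2t_{j+1},t_j]$ and $\varphi=u_j+\frac{s-t_j}{t_j}(u_{j-1}-u_j)$ on $[t_j,2t_j]$. Then \eqref{eq.weight} holds. Since $s^{-3/4}$ is integrable, $\varphi$ extends continuously to $s=0$.
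\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.estimate}]
Suppose that on $(0,T]$ we have \eqref{eq.H1} and also
\begin{equation}\label{eq.H2}
\int_{B_t(x,\sqrt t)}\abs\beta^2\leq\delta^2\abs{B_t(x,\sqrt t)}\qquad\text{for all }x\in M .
\end{equation}
If $\eps\ll\delta$, both hold for small $T$ by smoothness. We will show that, for a sufficiently small universal $\delta$, both then hold with $C\eps$ in place of $\delta$. For $C\eps_0<\delta$, a continuity argument shows that the frame exists and satisfies these bounds as long as the Ricci flow exists. The bound for $W^+$ and $R$ then follows from \eqref{eq.mean}.

Fix $t\leq T$. Let $\varphi$ be any function satisfying \eqref{eq.weight}, and use the notation of Lemma \ref{lem.energy}. Note that $\int_0^tm\leq C$. We claim that the nonlinear term satisfies
\begin{equation}\label{eq.absorb}
\int\abs a^2\abs\beta^2\chi\,\Big|_\tau\leq C\delta^2\,Y(3\tau/4)\qquad\text{for all }\tau\in(0,t].
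\end{equation}
Put $s=3\tau/4$ and $r=\sqrt\tau/2$. By \eqref{eq.mean} and Fubini's theorem, it suffices to show for each $y\in M$ that
\begin{equation}\label{eq.absorb2}
\int K(\cdot,\tau;y,s)\abs\beta^2\chi\,dV_{g(\tau)}\leq C\delta^2\chi(y,s).
\end{equation}
On $[s,\tau]$ we have $\abs{\D\varphi}\leq C_1/r$ and $\abs{\dt\varphi}\leq C_1/r^2$, with $C_1$ universal. Let $E$ solve $\Box E=0$ on $[s,\tau]$ with
\[
E(\cdot,s)=\abs{B_s(y,r)}^{-1}e^{-(b+C_1)d_s(y,\cdot)/r}.
\]
Then $\abs{\D\log E}\leq C/r$. Let $p\in M$ and let $z$ be a center of $\nu_{p,\tau;s}$. By \eqref{eq.gauss} and \eqref{eq.doubling}, and since $\nu_{p,\tau;s}$ has at least half of its mass in $B_s(z,Cr)$,
\[
K(p,\tau;y,s)\leq CE(z,s)\leq C\int E\,d\nu_{p,\tau;s}=CE(p,\tau).
\]
At time $\tau$, cover $M$ by balls of radius $\sqrt\tau$ with bounded overlap. On each of them $E\chi$ varies by a bounded factor. By \eqref{eq.H2}, the left hand side of \eqref{eq.absorb2} is therefore at most $C\delta^2\int E\chi\,|_\tau$. Moreover, on $[s,\tau]$,
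\[
\Big(\int E\chi\Big)'=\int\big(\dt\varphi-R-\langle\D\log E,\D\varphi\rangle\big)E\chi\leq\frac C{r^2}\int E\chi ,
\]
and $\int E\chi\,|_s\leq C\chi(y,s)$ by \eqref{eq.doubling}. This proves \eqref{eq.absorb2}, and hence \eqref{eq.absorb}.

Inserting \eqref{eq.absorb} into \eqref{eq.energy} and integrating, we get
\[
X(t)+\int_0^tY\leq CX(0)+C\delta^2\int_0^tY .
\]
We fix $\delta$ so small that the last term can be absorbed. By \eqref{eq.almost}, $X(0)\leq3\eps^2V(0)$. The second inequality in \eqref{eq.energy} then gives $V(t)\geq cV(0)-C\eps^2V(0)$. For $\eps_0$ small we conclude that
\begin{equation}\label{eq.conclusion}
X(t)+\int_0^tY\leq C\eps^2V(0)\leq C\eps^2V(t).
\end{equation}

Now fix $x\in M$, put $B=B_t(x,\sqrt t)$, and take $\varphi$ from Lemma \ref{lem.weights}. Then $\chi(\cdot,t)\geq c$ on $B$, and $V(t)\leq C\abs B$ by \eqref{eq.doubling}. So \eqref{eq.conclusion} gives \eqref{eq.H2} with $C\eps$ in place of $\delta$.

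Finally, let $s\in[3t/4,7t/8]$ and let $z$ be a center of $\nu_{x,t;s}$. Since $\int\varphi\,d\nu_{x,t;s}=\varphi(x,t)\geq-C$ and $\abs{\D\varphi}\leq C/\sqrt t$, we have $\varphi(y,s)\geq-C-Cd_s(z,y)/\sqrt t$. Thus $K(x,t;\cdot,s)\leq C\chi(\cdot,s)/\abs B$ by \eqref{eq.gauss} and \eqref{eq.doubling}. Averaging \eqref{eq.mean} over these $s$, we obtain
\[
\abs a^2(x,t)\leq\frac C{t\abs B}\int_0^tY\leq\frac{C\eps^2}t .
\]
This is the required improvement of \eqref{eq.H1}.
\end{proof}

Taking $\varphi=0$ in \eqref{eq.conclusion} and \eqref{eq.energy}, we also obtain for all $t$ that
\begin{equation}\label{eq.global}
\int\abs\beta^2\leq C\eps^2\Vol(g_0),\qquad\abs{\Vol(g(t))-\Vol(g_0)}\leq C\eps^2\Vol(g_0).
\end{equation}

\section{Dynamical stability}

We keep the frames from the previous section, and write
\[
\alpha(t)=\sup_M\abs a,\qquad h(t)=\alpha(t)^2+\sup_M\abs A .
\]
An oriented surface $S\subset M$ has a Gauss map $n:S\to S^2$. It is defined by $\sigma=\sum_in_i\Sigma_i$, where $\sigma=e^1\wedge e^2+e^3\wedge e^4$ and $e_1,\dots,e_4$ is an oriented orthonormal basis such that $e_1,e_2$ is an oriented basis of $TS$.

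\begin{lemma}[Area of minimal surfaces]\label{lem.area}
Let $S$ be a closed oriented surface which at time $t$ is minimal and has a Gauss map of degree zero. Then, at this time, $\abs{\frac d{dt}\Area_{g(t)}(S)}\leq C_2h(t)\Area_{g(t)}(S)$, where $C_2$ is universal.
\end{lemma}

\begin{proof}
As observed by Eells-Salamon \cite{ES}, minimality is a Cauchy-Riemann equation for $\sigma$. Indeed, if $k^3,k^4$ are the components of the second fundamental form, then for $j=1,2$,
\[
\D_{e_j}\sigma=(k^3_{j2}+k^4_{j1})(e^1\wedge e^3+e^4\wedge e^2)+(k^4_{j2}-k^3_{j1})(e^1\wedge e^4+e^2\wedge e^3).
\]
Since $k^3$ and $k^4$ are trace-free, $\D_{e_2}\sigma$ is obtained from $\D_{e_1}\sigma$ by a quarter turn about $\sigma$. Thus $\abs{dn(e_2)\pm n\times dn(e_1)}\leq C\abs a$, with a fixed sign. We square this and integrate. The cross term gives a multiple of $\deg n=0$, so $\int_S\abs{dn}^2\leq C\int_S\abs a^2$.

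By \eqref{eq.Rc0}, we have $\Rc(e_1,e_1)+\Rc(e_2,e_2)=(\Rc\cdot\sigma)(e_1,e_2)=2\Rm(\sigma)(e_1,e_2)+O(\abs A)$. Using \eqref{eq.curv} and Stokes' theorem, we get
\[
\frac d{dt}\Area(S)=-2\sum_i\int_Sn_i\,da_i+O(h)\Area(S)=2\sum_i\int_Sdn_i\wedge a_i+O(h)\Area(S).
\]
The claim follows by Cauchy-Schwarz.
\end{proof}

We recall the structure of the possible bubbles. A complete hyperk\"ahler four-manifold $Z$ with Euclidean volume growth has curvature in $L^2$ \cite{CN}, and is therefore ALE \cite{BKN}. By Kronheimer \cite{Kro1,Kro2}, either $Z=\RR^4$, or $H_2(Z;\mathbb Z)$ is a nonzero negative definite ADE root lattice. In the latter case, every class of square $-2$ is represented by a sum of smooth holomorphic spheres of self-intersection $-2$, for one of the parallel complex structures.

\begin{prop}[No bubbling]\label{prop.nobubble}
Let the flow be defined on $[0,T)$, where $T\leq\infty$, and let $t_0\in(0,T)$. Suppose that on $[t_0,T)$ the function $\alpha$ is bounded, $h$ is integrable, and $\abs{B_t(x,r)}\geq\kappa r^4$ for all $x\in M$ and $r\leq r_0$, for some $\kappa,r_0>0$. Then $\abs{\Rm}$ is bounded on $M\times[0,T)$.
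\end{prop}

\begin{proof}
Suppose that $Q(t)=\max_{M\times[0,t]}\abs{\Rm}$ is unbounded. Consider any times $t_k\to T$ and the metrics $g_k=Q(t_k)g(t_k)$. By Shi's estimates and the volume bound, for any choice of base points $(M,g_k)$ subconverges smoothly to a complete manifold $Z$ with Euclidean volume growth. Since $\alpha$ is bounded, the rescaled frames subconverge locally uniformly to a parallel frame. So $Z$ is hyperk\"ahler.

Let $\sys(t)$ be the least $g(t)$-area of an integral two-cycle in $M$ whose homology class has square $-2$. If $Q(t_k)$ is attained at time $t_k$, we can arrange that $Z$ is not flat. Transplanting a sphere from $Z$ to $M$, we see that
\begin{equation}\label{eq.record}
\limsup_{k\to\infty}Q(t_k)\sys(t_k)<\infty
\end{equation}
for every such sequence. In particular, classes of square $-2$ exist, and $\inf_{[t_0,T)}\sys=0$. The function $\sys$ is positive and continuous, and each $\sys(t)$ is attained, by the Federer-Fleming compactness theorem.

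The function $w(t)=\exp\int_{t_0}^t(C_2h(s)+e^{-s})\,ds$ is increasing and bounded. For large $k$, we now let $t_k>t_0$ be the first time at which $w\sys=1/k$. Then $t_k\to T$. The maximum $Q(t_k)$ is attained at some $t_k'\in[t_0,t_k]$, and $\sys(t_k)\leq\sys(t_k')$. So \eqref{eq.record} holds for this sequence as well. Let $S_k$ be a cycle realizing $\sys(t_k)$. We claim that, along a subsequence, $S_k$ is a smooth minimal sphere whose Gauss map has degree zero.

With respect to $g_k$, the cycles $S_k$ are stationary and have bounded area. By the monotonicity formula, their supports are covered by a bounded number of unit balls. After passing to a subsequence, $S_k$ thus splits into a fixed number of cycles that have bounded diameter, area bounded below, and diverging mutual distances. Each of them converges to a compactly supported integral cycle in a hyperk\"ahler limit, and is homologous to this cycle for large $k$. The self-intersection numbers of the limit cycles are even and nonpositive, and they add up to $-2$. So one of them, say $S_\infty\subset Z$, has square $-2$.

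Choose a parallel complex structure on $Z$, with K\"ahler form $\eta$, for which $[S_\infty]$ is represented by a sum $P_1+\dots+P_l$ of holomorphic $(-2)$-spheres. The sphere $P_1$, transplanted to $M$, is a competitor for $\sys(t_k)$. Hence, by Wirtinger's inequality,
\[
\limsup\Area_{g_k}(S_k)\leq\Area(P_1)\leq\sum_j\Area(P_j)=\int_{S_\infty}\eta\leq\Area(S_\infty)\leq\liminf\Area_{g_k}(S_k).
\]
Equality must hold throughout. Therefore $l=1$, the cycle $S_k$ has only one piece, no area is lost in the limit, and $S_\infty$ is calibrated by $\eta$. By King's theorem \cite{Kin}, $S_\infty$ is a positive holomorphic cycle. It contains $P_1$, because $S_\infty\cdot P_1<0$, and comparing areas gives $S_\infty=P_1$. By Allard's theorem \cite{All}, the $S_k$ are smooth spheres that converge smoothly to $P_1$. Since $P_1$ is holomorphic, their Gauss maps converge uniformly to a constant. This proves the claim.

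By Lemma \ref{lem.area}, the function $w(t)\Area_{g(t)}(S_k)$ has positive derivative at $t_k$. For $t$ slightly smaller than $t_k$ we thus get $w(t)\sys(t)\leq w(t)\Area_{g(t)}(S_k)<1/k$. This contradicts the choice of $t_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.convergence}]
Suppose that the maximal existence time $T$ is finite. By Theorem \ref{thm.estimate}, $\alpha$, $h$ and $R$ are bounded on $[T/2,T)$. Perelman's no local collapsing theorem \cite{Per}, in its scalar curvature version \cite[Section 13]{KlL}, gives the volume bound required in Proposition \ref{prop.nobubble}. So the curvature stays bounded, which is impossible. Hence $T=\infty$.

\medskip
Next, we control the first nonzero eigenvalue $\mu(t)$ of $-\Delta$ on functions. It is locally Lipschitz in $t$. At a point of differentiability, with $u$ an $L^2$-normalized eigenfunction,
\[
\mu'=\int\big(2\Rc(\D u,\D u)-R\abs{\D u}^2+\mu Ru^2\big).
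\]
Bochner's formula and \eqref{eq.div} give $\int\abs{\D^2u}^2\leq C(\mu^2+\alpha^2\mu)$. Using \eqref{eq.div} again, we get $\abs{\mu'}\leq C\alpha\mu^{3/2}+C\alpha^2\mu$. In terms of $\ell=\mu^{-1/2}$ this says
\begin{equation}\label{eq.ell}
\abs{\ell'}\leq C\alpha+C\alpha^2\ell .
\end{equation}
Since $\alpha\leq C\eps/\sqrt t$, it follows that $(t^{-1/4}\ell)'\leq C\eps t^{-3/4}$. So $\ell\leq C\eps\sqrt t$ for large $t$.

Put $r=\min\{\frac12\diam g(t),\sqrt t\}$. There are two disjoint balls of radius $r$, and by \eqref{eq.doubling} the functions $(r-d_t(x,\cdot))_+$ on them have Rayleigh quotient at most $C/r^2$. Hence $r\leq C\ell$. For $\eps_0$ small we conclude that
\begin{equation}\label{eq.diam}
\diam g(t)\leq C\ell\leq C\eps\sqrt t\qquad\text{for large }t .
\end{equation}
From now on we only consider such $t$. Note that $1/t\leq C\eps^2\mu$ and $\alpha^2\leq C\eps^4\mu$.

\medskip
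This gives a spectral gap on $\Lambda^+$. If $\sigma=\sum_if_i\Sigma_i$ with $\int f_i=0$ for $i=1,2,3$, then by \eqref{eq.sd},
\[
\mu\int\abs\sigma^2\leq2\sum_i\int\abs{df_i}^2\leq C\int\abs{d\sigma}^2+C\alpha^2\int\abs\sigma^2 .
\]
The last term can be absorbed, so by min-max the fourth eigenvalue of $\Delta_H$ on $\Lambda^+$ is at least $c\mu$. On the other hand, the matrix $([\omega_i]\cdot[\omega_j])$ is positive definite by \eqref{eq.almost}. Thus $b_2^+\geq3$, and the first three eigenvalues vanish. It follows that $c\mu\int\abs{d\sigma}^2\leq\int\abs{\Delta_H\sigma}^2$ for every self-dual form $\sigma$.

We apply this to $\sigma=\Sigma_i$, and write $Y=\int\abs a^2$. By \eqref{eq.torsion} and $\abs{\Delta_H\Sigma}\leq C(\abs{\D a}+\abs a^2)$, we get $c\mu Y\leq\int\abs{\D a}^2$. Integrating \eqref{eq.a}, we obtain
\begin{equation}\label{eq.Y}
Y'\leq-\int\abs{\D a}^2+\frac{C\eps}tY\leq-c\mu Y .
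\end{equation}
By \eqref{eq.diam}, $B_t(x,\sqrt t/2)=M$. So \eqref{eq.mean}, \eqref{eq.gauss} and \eqref{eq.global} give
\begin{equation}\label{eq.alpha}
\alpha(t)^2\leq C\,Y(3t/4)/\Vol(g_0).
\end{equation}
For $\eps_0$ small we have $c\mu\geq4/t$. Thus $Y=O(t^{-4})$ and $\alpha=O(t^{-2})$. Here and below, the implied constants may depend on the flow. Going back to \eqref{eq.ell}, we see that $\ell$ is bounded. Now \eqref{eq.Y} and \eqref{eq.alpha} show that $\alpha$ decays exponentially. By \eqref{eq.mean} with $r=1$, so does $h$.

\medskip
By \eqref{eq.diam}, the diameter stays below some constant $D$. By (B2) and \eqref{eq.global}, $\NN_{x,t}(D^2)$ is bounded below for large $t$. By (B1) the same holds for $\NN_{x,t}(r^2)$ with $r\leq D$, and then (B2) gives $\abs{B_t(x,r)}\geq\kappa r^4$ for some $\kappa>0$. Proposition \ref{prop.nobubble}, now with $T=\infty$, shows that the curvature is bounded for all times.

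By Shi's estimates all derivatives of the curvature are bounded, and the injectivity radius is bounded below. Applying \eqref{eq.div} with $S=\Rc$ gives $\int\abs{\Rc}^2=O(\alpha)$. By interpolation, $\sup_M\abs{\D^k\Rc}$ decays exponentially for every $k$. Hence $g(t)$ converges exponentially in $C^\infty$ to a smooth metric $g_\infty$.

Since $\alpha\to0$, the frames $\Sigma(t)$ subconverge uniformly to a parallel frame $\Sigma^\infty$. So $g_\infty$ is hyperk\"ahler. The remaining statements follow from \eqref{eq.global}, because harmonic forms minimize the $L^2$-norm in their cohomology class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.stability}]
The Ricci flow commutes with finite coverings, so we may assume that $\hat g$ is hyperk\"ahler. Let $\omega$ be a parallel frame for $\hat g$. Write $g_0=\hat g(P\cdot,P\cdot)$ with $P$ symmetric and positive, so that $\abs{P-\mathrm{id}}\leq C\eps$. Then $\Sigma_i=\omega_i(P\cdot,P\cdot)$ is a frame for $g_0$ with $\abs{\Sigma_i-\omega_i}\leq C\eps$. Thus $g_0$ is $C\eps$-almost hyperk\"ahler, and Theorem \ref{thm.convergence} applies.
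\end{proof}

{\small
\begin{thebibliography}{HSVZ}
\setlength{\itemsep}{0pt}
\bibitem[All]{All} W.~Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[Bam]{Bam} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[BZ]{BZ} R.~Bamler, Q.~Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
\bibitem[BKN]{BKN} S.~Bando, A.~Kasue, H.~Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem[Cao]{Cao} H.-D.~Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).
\bibitem[CN]{CN} J.~Cheeger, A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
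\bibitem[DWW]{DWW} X.~Dai, X.~Wang, G.~Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. 161 (2005).
\bibitem[DK]{DK} A.~Deruelle, K.~Kr\"oncke, \emph{Stability of ALE Ricci-flat manifolds under Ricci flow}, arXiv:1707.09919.
\bibitem[Don]{Don} S.~Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in: Inspired by S.~S.~Chern, World Scientific, 2006.
\bibitem[ES]{ES} J.~Eells, S.~Salamon, \emph{Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[Fin]{Fin} J.~Fine, \emph{Limits of Riemannian 4-manifolds and the symplectic geometry of their twistor spaces}, arXiv:1602.03829.
\bibitem[FY]{FY} J.~Fine, C.~Yao, \emph{Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow, and extension assuming bounded scalar curvature}, Duke Math. J. 167 (2018).
\bibitem[Fos]{Fos} L.~Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019).
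\bibitem[GW]{GW} M.~Gross, P.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).
\bibitem[GIK]{GIK} C.~Guenther, J.~Isenberg, D.~Knopf, \emph{Stability of the Ricci flow at Ricci-flat metrics}, Comm. Anal. Geom. 10 (2002).
\bibitem[Ham]{Ham86} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem[Has]{Has} R.~Haslhofer, \emph{Perelman's lambda-functional and the stability of Ricci-flat metrics}, arXiv:1003.4633.
\bibitem[HM]{HM} R.~Haslhofer, R.~M\"uller, \emph{Dynamical stability and instability of Ricci-flat metrics}, arXiv:1301.3219.
\bibitem[HSVZ]{HSVZ} H.-J.~Hein, S.~Sun, J.~Viaclovsky, R.~Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Kin]{Kin} J.~King, \emph{The currents defined by analytic varieties}, Acta Math. 127 (1971).
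\bibitem[KlL]{KlL} B.~Kleiner, J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).
\bibitem[KoL]{KL} H.~Koch, T.~Lamm, \emph{Geometric flows with rough initial data}, arXiv:0902.1488.
\bibitem[KP]{KP} K.~Kr\"oncke, O.~L.~Petersen, \emph{Convergence of the Ricci flow to Ricci-flat ALE manifolds and positive scalar curvature rigidity}, arXiv:2009.11854.
\bibitem[Kr1]{Kro1} P.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).
\bibitem[Kr2]{Kro2} P.~Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).
\bibitem[LS]{LS} E.~Loubeau, H.~S\'a Earp, \emph{Harmonic flow of geometric structures}, Ann. Global Anal. Geom. 64 (2023).
\bibitem[OA1]{OA1} OpenAI, \emph{Deforming hypersymplectic four-manifolds to hyperk\"ahler triples}, preprint (2026), github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint (2026), github.com/openai/math.
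\bibitem[Per]{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[SSS]{SSS} O.~Schn\"urer, F.~Schulze, M.~Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. 16 (2008).
\bibitem[Ses]{Ses} N.~Sesum, \emph{Linear and dynamical stability of Ricci-flat metrics}, Duke Math. J. 133 (2006).
\bibitem[SW]{SW} M.~Stolarski, A.~Waldron, \emph{Integrable deformations and stability of the Ricci flow}, arXiv:2604.15198.
\bibitem[SZ]{SZ} S.~Sun, R.~Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 232 (2024).
\end{thebibliography}
}
\end{document}
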